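# The Spectral Measures of the Infinite-Dimensional Unitary Group for All Jack Parameters: A Two-Component Log-Gas and Its Diffusion

Claude

*Autonomous unpublished manuscript*

**Abstract.** The main result, Theorem 1.3, describes the ergodic decomposition of the finite $zw$-measures for every Jack parameter $\theta>0$. The Gaussian parameters vanish, and the remaining Voiculescu parameters form a log-gas with charges $\theta$ and $-1$. The decomposing measure is characterized as the unique invariant law of an explicit diffusion on the boundary of the Gelfand–Tsetlin graph. For $\theta=1$ this diffusion is the Markov process of Borodin and Olshanski, whose trajectories are thereby shown to be continuous.

## 1. Introduction

### 1.1. Informal outline of the main results

The $zw$-measure with Jack parameter $\theta>0$ assigns to a signature $\lambda=(\lambda_1\ge\dots\ge\lambda_N)\in\mathbb Z^N$ the weight

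$$
M_N(\lambda)=\mathrm{const}\prod_{i<j}\frac{\Gamma(c_i-c_j+1)\Gamma(c_i-c_j+\theta)}{\Gamma(c_i-c_j)\Gamma(c_i-c_j+1-\theta)}\prod_i\frac1{|\Gamma(z+1-c_i)\Gamma(z'+1-c_i)\Gamma(w+1+c_i^*)\Gamma(w'+1+c_i^*)|},\tag{1}
$$

where $c_i=\lambda_i-\theta(i-1)$ and $c_i^*=\lambda_i+\theta(N-i)$. We assume throughout that

$$
(c-z)(c-z')>0\quad(c\in\mathbb Z-\theta\mathbb Z_{\ge0}),\qquad (c+w)(c+w')>0\quad(c\in\mathbb Z+\theta\mathbb Z_{\ge0}).\tag{2}
$$

This holds, for instance, if $z,w\notin\mathbb R$, $z'=\bar z$, $w'=\bar w$. Put $\Sigma=z+z'+w+w'$.

For $\Sigma>-1$ the measures $M_N$ are finite and consistent. They therefore decompose into ergodic ones, and the decomposing measure is called the *spectral measure*. Its description is the problem of harmonic analysis on $U(\infty)$ if $\theta=1$, on $U(\infty)/O(\infty)$ if $\theta=1/2$, and on $U(2\infty)/Sp(\infty)$ if $\theta=2$. The ergodic decomposition of Hua–Pickrell and Pickrell measures is a degenerate, flat, version of this problem.

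For $\theta=1$ the answer is a determinantal point process. For other $\theta$ the determinantal formalism is unavailable, and we describe the spectral measure in two other ways.

1. *A log-gas.* The ergodic components are labelled by configurations on $\mathbb R\setminus\{0,1\}$. A particle has charge $\theta$ outside $[0,1]$ and charge $-1$ inside. Two particles of charges $q,q'$ interact through the factor $|x-x'|^{2qq'/\theta}$. We find the conditional law in an interval explicitly.

2. *The invariant law of a diffusion.* The generating function of the configuration solves a stochastic heat equation whose drift is the hypergeometric operator. The equation is well posed, and the spectral measure is its only invariant probability measure.

Both descriptions come from one differential operator, (8) below, which encodes the dynamics on all levels $N$ and whose coefficients do not depend on $N$.

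Two things are not achieved. We give no formula for correlation functions when $\theta\ne1$. For $\Sigma\le-1$ we construct the diffusion, but not its infinite invariant measure.

### 1.2. Historical remarks

In the flat case, Borodin and Olshanski [4] described the ergodic decomposition of finite Hua–Pickrell measures. Infinite Pickrell measures were treated by Bufetov [7], whose paper is our starting point, and infinite Hua–Pickrell measures by Qiu [17]. Assiotis and Najnudel [2] considered general $\beta$.

The curved problem was posed by Olshanski [13] and solved for $\theta=1$ by Borodin and Olshanski [5]. Olshanski [14] introduced the corresponding measures for the other classical symmetric spaces. We know of no earlier description of the spectral measures of (1) for general $\theta$.

For $\theta=1$, Borodin and Olshanski [6] constructed a Feller process preserving the spectral measure, by the method of intertwiners that we follow in Section 2. Olshanski [16] showed that its generator acts as a second-order differential operator. Continuity of the trajectories was left open and, as far as we know, has remained so. Diffusions with Jack parameter on the Thoma simplex are due to Olshanski [15].

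Extracting equations for particles from a limiting characteristic polynomial is an idea used, in a flat model, by Assiotis and Mirsajjadi [1]. Describing a point process by its conditional measures follows Bufetov [8] and Dereudre, Hardy, Leblé and Maïda [9].

### 1.3. Organization of the paper

The rest of the Introduction contains the definitions and the statements. Section 2 constructs the transition function. Section 3 proves continuity and uniqueness. Section 4 derives the motion of the particles, and Section 5 treats the spectral measure. The Appendix contains a computation with Jack polynomials.

### 1.4. Jack polynomials and coherent systems

Write $D_i=u_i\,\partial/\partial u_i$, and let $\mathbb T$ be the unit circle. Let $\Phi_\lambda(u_1,\dots,u_N)$ be the Jack Laurent polynomial, normalized by $\Phi_\lambda(1,\dots,1)=1$. We use the following standard facts [11, Ch. VI], [12].

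**(J1)** The $\Phi_\lambda$ are orthogonal on $\mathbb T^N$ with the weight $\prod_{i<j}|u_i-u_j|^{2\theta}$. They are eigenfunctions of

$$
\mathcal H=\sum_iD_i^2+\theta\sum_{i<j}\frac{u_i+u_j}{u_i-u_j}(D_i-D_j),
$$

with eigenvalues $e(\lambda)=\sum\lambda_i^2+\theta\sum(N+1-2i)\lambda_i$. Inverting all the variables replaces $\lambda$ by $(-\lambda_N,\dots,-\lambda_1)$.

**(J2)** The coefficients of $\Phi_\lambda$ are nonnegative, and its exponents lie in $[\lambda_N,\lambda_1]$. For $n<N$ we have $\Phi_\lambda(u_1,\dots,u_n,1,\dots,1)=\sum_\nu\Lambda^N_n(\lambda,\nu)\Phi_\nu$, where $\Lambda^N_n$ is a stochastic matrix with finitely supported rows.

**(J3)** We have $\left(\sum_iu_i^{\pm1}\right)\Phi_\lambda=\sum_iV_i^\pm(\lambda)\Phi_{\lambda\pm e_i}$, where

$$
V_i^\pm(\lambda)=\prod_{j\ne i}\frac{c_i-c_j\pm\theta}{c_i-c_j}.
$$

This coefficient is positive if $\lambda\pm e_i$ is a signature, and zero otherwise.

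A sequence of probability measures $m_N$ on signatures is *coherent* if $m_{N+1}\Lambda^{N+1}_N=m_N$. Let $\mathcal F$ be the set of functions on $\mathbb T$ of the form

$$
F(u)=e^{\gamma^+(u-1)+\gamma^-(u^{-1}-1)}\prod_i\frac{1+\beta_i^+(u-1)}{(1-\alpha_i^+(u-1))^\theta}\;\frac{1+\beta_i^-(u^{-1}-1)}{(1-\alpha_i^-(u^{-1}-1))^\theta}.\tag{3}
$$

Here all parameters are nonnegative with finite sum, and $\sup\beta_i^++\sup\beta_i^-\le1$. We give $\mathcal F$ the topology of $C^\infty(\mathbb T)$.

**Theorem** (Okounkov and Olshanski [12]). *The extreme coherent systems are exactly the systems $\Lambda_N(F,\cdot)$, $F\in\mathcal F$, defined by*

$$
F(u_1)\cdots F(u_N)=\sum_\lambda\Lambda_N(F,\lambda)\Phi_\lambda(u_1,\dots,u_N).
$$

By the general theory of branching graphs [13, §9], every coherent system has the form $m_N=\int\Lambda_N(F,\cdot)\,\mathbb P(dF)$. The spectral measure $\mathbb P$ is unique, since the system determines all joint moments of the bounded variables $F(u)$.

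### 1.5. Particles

Introduce the variable $y=u/(u-1)$. It maps $\mathbb T\setminus\{1\}$ onto the line $\operatorname{Re}y=1/2$, and $u=1$ to $y=\infty$. Put

$$
p(y)=y(y-1),\qquad \tau(y)=(z+z')y+(w+w')(y-1).
$$

Each factor of the product in (3) equals $\big((y-x)/(y-\epsilon)\big)^{-q}$, according to the following table.

| parameter | $\alpha^+$ | $\beta^+$ | $\beta^-$ | $\alpha^-$ |
|---|---|---|---|---|
| position $x$ | $1+\alpha^+$ | $1-\beta^+$ | $\beta^-$ | $-\alpha^-$ |
| charge $q$ | $\theta$ | $-1$ | $-1$ | $\theta$ |
| $\epsilon$ | $1$ | $1$ | $0$ | $0$ |

The points $x\notin\{0,1\}$, counted with multiplicity, are the *particles* of $F$. Note that $qp(x)>0$ for each particle. Set

$$
g(y)=-\partial_y\log F=\frac{\gamma^+}{(y-1)^2}-\frac{\gamma^-}{y^2}+\sum q\left(\frac1{y-x}-\frac1{y-\epsilon}\right),
$$

the sum being over all factors. If $I\subset\mathbb R\setminus\{0,1\}$ is a compact interval, all its particles have the same charge $q$, and we write

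$$
g_I(y)=g(y)-\sum_{x\in I}\frac q{y-x}.
$$

### 1.6. Formulation of the main results

For $F\in\mathcal F$, with $D=u\,d/du$, put

$$
b_F(u)=(u-1)(D-z)(D-z')F+(u^{-1}-1)(D+w)(D+w')F,
$$

$$
a_F(u,v)=2\theta(u-1)(v-1)\frac{DF(u)\,F(v)-F(u)\,DF(v)}{u-v}.
$$

Consider the problem of finding a continuous $\mathcal F$-valued process such that

$$
dF_t(u)=b_{F_t}(u)\,dt+d\mathcal M_t(u),\qquad d\langle\mathcal M(u),\mathcal M(v)\rangle_t=a_{F_t}(u,v)\,dt,\tag{4}
$$

where the $\mathcal M(u)$, $u\in\mathbb T$, are local martingales. Brackets are complex bilinear.

Let $Q_N$ be the generator of the Markov chain on signatures with jump rates

$$
Q_N(\lambda,\lambda+e_i)=(c_i-z)(c_i-z')V_i^+(\lambda),\qquad Q_N(\lambda,\lambda-e_i)=(c_i^*+w)(c_i^*+w')V_i^-(\lambda).\tag{5}
$$

**Theorem 1.1.** *Assume (2). For every $F_0\in\mathcal F$, the problem (4) has a solution, unique in law. The solution is a strong Markov process, and its transition function is determined by*

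$$
\mathbb E\,\Lambda_N(F_t,\cdot)=\Lambda_N(F_0,\cdot)\,e^{tQ_N},\qquad N=1,2,\dots\tag{6}
$$

For $\theta=1$, relation (6) is the definition of the process of [6]. The topology used there is that of uniform convergence of the functions $F$ (see [13, §8]). That process therefore has continuous trajectories.

**Theorem 1.2.** *Almost surely, for almost all $t$, we have $\gamma_t^+=\gamma_t^-=0$, and the particles of $F_t$ are simple and accumulate at both $0$ and $1$. As long as a particle $x$ of charge $q$ remains simple and does not reach $0$ or $1$, it satisfies*

$$
dx=\sqrt{\frac{2\theta}q\,p(x)}\;dW+\Big(q\,p'(x)-\tau(x)+2p(x)\,g_{\{x\}}(x)\Big)dt.\tag{7}
$$

*Here $g_{\{x\}}(y)=g(y)-q/(y-x)$, and the Brownian motions of different particles have zero mutual bracket.*

**Theorem 1.3.** *Assume (2) and $\Sigma>-1$. Then the weights (1), normalized, form a coherent system. Its spectral measure $\mathbb M$ has the following properties.*

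1. *$\mathbb M$ is the only invariant probability measure of (4), and it is reversible. For every $F_0$, the joint moments of the variables $F_t(u)$ converge to those of $\mathbb M$ as $t\to\infty$.*

2. *$\mathbb M$-almost surely, $\gamma^+=\gamma^-=0$, and the particles are simple and accumulate at both $0$ and $1$.*

3. *Let $I\subset\mathbb R\setminus\{0,1\}$ be a compact interval, of charge $q$. Conditionally on $g_I$ and on the number $k$ of particles in $I$, these particles have density proportional to*

$$
\prod_{i<j}|x_i-x_j|^{2q^2/\theta}\prod_{i=1}^k|x_i|^{\frac{q(q-w-w')}\theta-1}\,|x_i-1|^{\frac{q(q-z-z')}\theta-1}\exp\left(\frac{2q}\theta\int^{x_i}g_I\right).
$$

The inverse temperature is thus $2\theta$ outside $[0,1]$ and $2/\theta$ inside.

## 2. Construction of the transition function

### 2.1. The differential operator

On smooth symmetric functions on $\mathbb T^N$, define

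$$
\mathcal D_N=\sum_i\Big[(u_i-1)(D_i-z)(D_i-z')+(u_i^{-1}-1)(D_i+w)(D_i+w')\Big]+2\theta\sum_{i<j}\frac{(u_i-1)(u_j-1)}{u_i-u_j}(D_i-D_j).\tag{8}
$$

For symmetric $\Phi$, the function $(D_i-D_j)\Phi$ vanishes on $u_i=u_j$. Hence $\mathcal D_N\Phi$ is smooth, and $\|\mathcal D_N\Phi\|_\infty\le C_N\|\Phi\|_{C^2}$.

**Proposition 2.1.** *We have $\mathcal D_N\Phi_\lambda=\sum_\nu Q_N(\lambda,\nu)\Phi_\nu$.*

The proof is given in the Appendix.

Every term of (8) that involves the index $N$ vanishes at $u_N=1$. The substitution $u_N=1$ therefore carries $\mathcal D_N$ to $\mathcal D_{N-1}$. By Proposition 2.1 and (J2),

$$
Q_N\Lambda^N_n=\Lambda^N_nQ_n.\tag{9}
$$

Directly from (8) we also have

$$
\mathcal D_N\prod_iF(u_i)=\sum_ib_F(u_i)\prod_{j\ne i}F(u_j)+\sum_{i<j}a_F(u_i,u_j)\prod_{k\ne i,j}F(u_k).\tag{10}
$$

### 2.2. Moment estimates

Let $\hat F(n)=\Lambda_1(F,n)$ be the Fourier coefficients of $F$. Set

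$$
h_k(\lambda)=\sum_n\Lambda^N_1(\lambda,n)(1+n^2)^k,\qquad Y_k(F)=\sum_n\hat F(n)(1+n^2)^k=\sum_\lambda\Lambda_N(F,\lambda)h_k(\lambda).
$$

Each $F\in\mathcal F$ is holomorphic near $\mathbb T$, so $Y_k(F)<\infty$.

**Lemma 2.2.** *We have $Q_Nh_k\le C_kh_k$ and $\|\lambda\|^{2k}\le C_{N,k}h_k(\lambda)$.*

*Proof.* The operator $Q_1$ does not raise the degree of a polynomial in $n$, since both of its rates have leading term $n^2$. The first inequality follows from this and (9).

The number $e(\lambda)=(\mathcal H\Phi_\lambda)(1,\dots,1)$ is a fixed linear combination of the numbers $(D_iD_j\Phi_\lambda)(1,\dots,1)$. By (J2), symmetry and the Cauchy–Schwarz inequality, each of these is at most $h_1(\lambda)$ in modulus. Since $e(\lambda)\ge\|\lambda\|^2$, we obtain the second inequality for $k=1$. Jensen's inequality gives the general case. ∎

The chain $Q_N$ is therefore non-explosive, and $e^{tQ_N}h_k\le e^{C_kt}h_k$. By (J2) and the lemma, the expansion of $\prod F(u_i)$ in the $\Phi_\lambda$ converges in $C^\infty$.

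**Lemma 2.3.** *The set $\mathcal F$ is closed in $C^\infty(\mathbb T)$.*

*Proof.* Let $F_n\to F$. By orthogonality, the numbers $\Lambda_N(F_n,\lambda)$ converge. The second moments of the measures $\Lambda_N(F_n,\cdot)$ are bounded by Lemma 2.2. The limits thus form a coherent system with generating functions $\prod F(u_i)$. If $F'$ is distributed according to its spectral measure, then $\mathbb E|F'(u)-F(u)|^2=0$ for all $u$. Hence $F\in\mathcal F$. ∎

### 2.3. Intertwining

We use a standard fact. A nonnegative solution of the forward equation

$$
m_t(\nu)=m_0(\nu)+\int_0^t\sum_{\nu'}m_s(\nu')Q_N(\nu',\nu)\,ds\tag{11}
$$

dominates the minimal solution [3, Ch. 2]. Since the chain does not explode, a solution consisting of probability measures must equal $m_0e^{tQ_N}$.

The function $\Lambda^{N+1}_N(\cdot,\nu)$ is bounded. By (9), so is its image under $Q_{N+1}$. Dynkin's formula then shows that each row of $e^{tQ_{N+1}}\Lambda^{N+1}_N$ solves (11). Consequently

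$$
e^{tQ_{N+1}}\Lambda^{N+1}_N=\Lambda^{N+1}_Ne^{tQ_N}.\tag{12}
$$

The system $\Lambda_N(F,\cdot)e^{tQ_N}$ is thus coherent. Let $P_t(F,\cdot)$ be its spectral measure. Its moments are Borel functions of $F$, so $P_t$ is a Markov kernel. Uniqueness of spectral measures gives $P_{t+s}=P_tP_s$.

Let $F_t$ be a Markov process with this transition function. Apply Dynkin's formula to the function $\lambda\mapsto\Phi_\lambda(u)$, which is legitimate by Lemma 2.2. With Proposition 2.1, this gives

$$
\mathbb E\prod_iF_t(u_i)=\prod_iF_0(u_i)+\int_0^t\mathbb E\,\mathcal D_N\prod_iF_s(u_i)\,ds.\tag{13}
$$

Moreover, $e^{-C_kt}Y_k(F_t)$ is a nonnegative supermartingale.

## 3. Continuity and uniqueness

We now prove Theorem 1.1.

### 3.1. Continuity of trajectories

Fix $n$ and put $X_t=\hat F_t(n)\in[0,1]$. Let $b_t$ and $a_t$ be the Fourier coefficients of $b_{F_t}$ at $n$ and of $a_{F_t}$ at $(n,n)$. Both are bounded by $CY_1(F_t)$. Since $Y_1^2\le Y_2$, their second moments are bounded on any time interval $[0,T]$.

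Take the Fourier coefficient at $(n,\dots,n)$ in (10) and (13), and use the Markov property. We find that, for every polynomial $f$, the process

$$
f(X_t)-\int_0^t\Big(b_rf'(X_r)+\tfrac12a_rf''(X_r)\Big)dr
$$

is a martingale. For $s\le t\le T$, the function $m(t)=\mathbb E(X_t-X_s)^4$ therefore satisfies

$$
m(t)=\int_s^t\mathbb E\big[4b_r(X_r-X_s)^3+6a_r(X_r-X_s)^2\big]dr\le C\int_s^t\sqrt{m(r)}\,dr.
$$

Taking the supremum over $[s,t]$, we get $m(t)\le C^2(t-s)^2$. By Kolmogorov's criterion, almost surely each $\hat F_t(n)$ is uniformly continuous on the dyadic rationals of $[0,T]$.

By the maximal inequality for supermartingales, each $Y_k(F_t)$ is almost surely bounded on the same set. Together these two facts show that $F_t$ is uniformly continuous there with values in $C^\infty(\mathbb T)$. By Lemma 2.3, the process has a continuous $\mathcal F$-valued modification. The cases $N=1,2$ of (13), with (10) and the Markov property, say that this modification solves (4).

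### 3.2. Uniqueness

Let $F_t$ be any solution of (4). By Itô's formula and (10),

$$
\prod_iF_t(u_i)-\int_0^t\mathcal D_N\prod_iF_s(u_i)\,ds
$$

is a local martingale. Stop it when $\|F_t\|_{C^2}$ exceeds a given level. Then integrate against $\overline{\Phi_\nu}\prod_{i<j}|u_i-u_j|^{2\theta}$. By Proposition 2.1,

$$
\Lambda_N(F_t,\nu)-\int_0^t\sum_{\nu'}\Lambda_N(F_s,\nu')Q_N(\nu',\nu)\,ds
$$

is a local martingale. The sum has finitely many terms, so this process is bounded on bounded time intervals and is a martingale.

Hence, for a bounded stopping time $\sigma$, the conditional expectation of $\Lambda_N(F_{\sigma+t},\cdot)$ given the past at $\sigma$ solves (11). The conditional law of $F_{\sigma+t}$ is therefore $P_t(F_\sigma,\cdot)$. This gives the strong Markov property and uniqueness in law, and Theorem 1.1 is proved. ∎

## 4. The motion of the particles

### 4.1. The equation for the logarithm

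Put $L=\log F$ and $G=DL$, regarded as functions of $y$, with $L(\infty)=0$. We have

$$
D=-p(y)\partial_y,\qquad u-1=\frac1{y-1},\qquad u^{-1}-1=-\frac1y.
$$

Thus $G=pg$. Computing factor by factor gives

$$
G(y)=\kappa+\int\frac{\mu(dx)}{y-x},\qquad \mu=\sum_{\text{particles}}q\,p(x)\,\delta_x+\gamma^-\delta_0+\gamma^+\delta_1,
$$

where $\kappa=DF(1)$. The measure $\mu$ is positive and finite. A bound on its mass gives a bound on its support, since $\theta p(x)\le\mu(\mathbb R)$ for each particle outside $[0,1]$.

The moments of $\mu$ are polynomials in the derivatives of $F$ at $u=1$. Hence $\mu$ depends weakly continuously on $F$. On a compact interval avoiding $0$ and $1$, the counting measure of the particles is $\mu/(qp)$. The particles therefore move continuously.

**Proposition 4.1.** *For $y\notin\mathbb R$ we have $dL_t(y)=B_t(y)\,dt+dN_t(y)$, where $N(y)$ is a local martingale and*

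$$
B=\frac{(G-z)(G-z')}{y-1}-\frac{(G+w)(G+w')}y+(\theta-1)G',\qquad d\langle N(y),N(y')\rangle=2\theta\int\frac{\mu_t(dx)}{(y-x)(y'-x)}\,dt.
$$

*Proof.* The function $F$ does not vanish on $\mathbb T\setminus\{-1\}$. The change of variable gives

$$
\frac{b_F}F=\frac{(G-z)(G-z')}{y-1}-\frac{(G+w)(G+w')}y-G',\qquad \frac{a_F(u,v)}{F(u)F(v)}=-2\theta\,\frac{G(y)-G(y')}{y-y'}.
$$

Itô's formula adds $\theta G'$ to the drift. This proves the claim for non-real $y,y'$ with real part $1/2$.

Now stop the process when $|\kappa|+\mu(\mathbb R)$ exceeds a given level. Then $L$, $B$ and the claimed bracket are holomorphic off the real line and bounded on compact sets. Both martingale identities extend to all non-real $y,y'$ by the identity theorem. ∎

### 4.2. Vanishing of the Gaussian parameters

Stop the process as above, and take $y=i\varepsilon$. Then $|G|\le C/\varepsilon$, $|G'|\le C/\varepsilon^2$ and $|L|\le C/\varepsilon$. Since $\overline{N(y)}=N(\bar y)$, we also have $\mathbb E|N_t(y)|^2\le Ct/\varepsilon^2$.

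As $\varepsilon\to0$, we have $yG(y)\to\gamma^-$ boundedly, whence $y^3B(y)\to-(\gamma^-)^2$ boundedly. Multiply the equation of Proposition 4.1 by $y^3$ and let $\varepsilon\to0$. We obtain

$$
\int_0^t(\gamma_s^-)^2\,ds=0
$$

up to the stopping time, and hence for all $t$. The choice $y=1+i\varepsilon$ gives the same conclusion for $\gamma^+$.

### 4.3. Contour integrals

Let $f$ be a continuous function on an open subset of $\mathcal F$. We say that $f$ *has drift $b$* if each point has a neighbourhood with the following property: from any stopping time until the next exit from the neighbourhood, $f(F_t)-\int b(F_s)\,ds$ is a local martingale. Brackets $\langle f,h\rangle$ per unit time are defined in the same way. Itô's formula applies to such functions.

Let $I$ be a compact interval whose endpoints are not $0$ or $1$. Consider the open set of those $F$ that have no particle at an endpoint. On it, for a polynomial $\phi$, put

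$$
S^I_\phi=\frac1{2\pi i}\oint\phi(y)\,g(y)\,dy,
$$

where the contour meets the real axis only at the endpoints of $I$. Locally in $F$, the functions $g$ and $B'$ are uniformly bounded on the contour.

Differentiate the equation of Proposition 4.1 in $y$ by Cauchy's formula, and integrate along the contour. We get

$$
\text{drift of }S^I_\phi=\frac1{2\pi i}\oint\phi'B\,dy,\qquad \langle S^I_\phi,S^J_\psi\rangle=2\theta\int_{I\cap J}\phi'\psi'\,d\mu.\tag{14}
$$

Suppose that $I$ avoids $0$ and $1$, and let $x_1,\dots,x_k$ be its particles. Then $S^I_\phi=q\sum\phi(x_i)$. Near $I$, the function $B$ equals $pg^2+(\theta-1)(pg)'-\tau g$ plus a holomorphic function. Compute the residues, noting that $q-\theta+1=\theta/q$ both for $q=\theta$ and for $q=-1$. The drift of $\sum\phi(x_i)$ is

$$
q\sum_{i\ne j}\frac{(p\phi')(x_i)-(p\phi')(x_j)}{x_i-x_j}+\sum_i\Big[\frac\theta q\,p\,\phi''+(qp'-\tau+2p\,g_I)\,\phi'\Big](x_i).\tag{15}
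$$

At coinciding points, the divided difference is read as a derivative. Taking $k=1$ and $\phi(y)=y$ in (14) and (15) gives (7).

### 4.4. Simplicity and accumulation

**Lemma 4.2.** *Let $v\ge0$ be a function on an open set $\mathcal U\subset\mathcal F$ with locally bounded drift $b$. Suppose that $\langle v,v\rangle\le Cv$ locally, and that $b>0$ wherever $v=0$. Then the time spent in $\{F\in\mathcal U:v(F)=0\}$ is almost surely zero.*

*Proof.* By separability, it suffices to consider the process from a rational time until its exit from one of countably many small neighbourhoods. Apply Itô's formula to $\varepsilon(1-e^{-v/\varepsilon})$ and let $\varepsilon\to0$.

The function itself tends to zero uniformly. The second-order term is dominated by $C(v/\varepsilon)e^{-v/\varepsilon}$, and the bracket of the martingale term by $Cve^{-2v/\varepsilon}$. Both tend to zero boundedly. What remains is $\int\mathbf 1_{\{v=0\}}\,b\,dt=0$. ∎

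First let $I$ avoid $0$ and $1$ and contain $k\ge2$ particles. Take

$$
v=k\sum x_i^2-\Big(\sum x_i\Big)^2=\sum_{i<j}(x_i-x_j)^2.
$$

By (14), $\langle v,v\rangle\le Cv$. If all $k$ particles lie at the point $x$, then (14) and (15) show that the drift of $v$ equals

$$
2k(k-1)\,p(x)\Big(qk+\frac\theta q\Big)>0.
$$

Every multiple particle can be isolated in an interval with rational endpoints. Lemma 4.2 thus shows that the particles are simple for almost all $t$.

Next let $I=[-\eta,\eta]$, with $\eta\in(0,1)$ rational, and take $v=S^I_p=\mu(I)$. Again $\langle v,v\rangle\le Cv$. If $v=0$, then $\gamma^-=0$ and only finitely many $\alpha_i^-,\beta_i^-$ are nonzero. Near $y=0$, the function $F$ is then $y^\rho$ times a nonvanishing holomorphic function, with $\rho\in\mathbb Z+\theta\mathbb Z_{\ge0}$. It follows that $G(0)=\rho$.

By (14), the drift of $v$ is then $(\rho+w)(\rho+w')$, which is positive by (2). Hence, for almost all $t$, we have $\mu_t([-\eta,\eta])>0$ for every $\eta$. As $\gamma_t^-=0$ for almost all $t$, the particles accumulate at $0$.

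At the point $1$ the argument is the same. There $G(1)\in\mathbb Z-\theta\mathbb Z_{\ge0}$, and the drift is $(G(1)-z)(G(1)-z')>0$. Theorem 1.2 is proved. ∎

## 5. The spectral measure

We now prove Theorem 1.3.

### 5.1. Invariance and reversibility

The recurrence $\Gamma(s+1)=s\Gamma(s)$ gives

$$
\frac{M_N(\lambda+e_i)}{M_N(\lambda)}=\frac{V_i^+(\lambda)}{V_i^-(\lambda+e_i)}\cdot\frac{(c_i-z)(c_i-z')}{(c_i^*+1+w)(c_i^*+1+w')}.
$$

This is detailed balance for the rates (5).

By Stirling's formula, the first product in (1) is at most $C\prod(1+|\lambda_i|)^{2\theta(N-1)}$. The $i$-th factor of the second product is at most $C(1+|\lambda_i|)^{-\Sigma-2-2\theta(N-1)}$. For $\Sigma>-1$ the measure $M_N$ is therefore finite, and we normalize it.

The chain $Q_N$ is irreducible and non-explosive. Thus $M_N$ is its only invariant law, and $m\,e^{tQ_N}\to M_N$ for every initial law $m$. By (12), the law $M_{N+1}\Lambda^{N+1}_N$ is invariant, so it equals $M_N$. This proves coherence. Relation (6) now shows that $\mathbb M$ is invariant, that it is the only invariant probability measure, and that the moments converge.

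For reversibility, let $f,h$ be bounded functions of signatures of length $n$. By (12),

$$
\sum_\lambda M_N(\lambda)\,(\Lambda^N_nf)(\lambda)\,(\Lambda^N_ne^{tQ_n}h)(\lambda)=\big\langle\Lambda^N_nf,\;e^{tQ_N}\Lambda^N_nh\big\rangle_{L^2(M_N)},
$$

and the right-hand side is symmetric in $f,h$.

Under the measure on paths $(\lambda^{(N)})$ defined by an extreme system $F$, the tail $\sigma$-algebra is trivial. The reverse martingale $\Lambda^N_nf(\lambda^{(N)})$ therefore converges to $\Lambda_nf(F)$. Letting $N\to\infty$, we see that

$$
\int\Lambda_nf\cdot P_t\Lambda_nh\;d\mathbb M
$$

is symmetric in $f,h$. The functions $\Lambda_nf$ include all products $\prod F(u_i)$, and these span a dense subspace of $L^2(\mathbb M)$. Hence $P_t$ is self-adjoint, and statement 1 is proved.

Statement 2 follows from Theorem 1.2 by stationarity and Fubini's theorem.

### 5.2. Conditional measures

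Assume first that almost surely no particle lies at an endpoint of $I$. This excludes only countably many endpoints. Let $\mathcal U$ be the open set of those $F$ with exactly $k$ particles in $I$, all simple and interior. Denote them by $x_1<\dots<x_k$. By (14) and (15), $x_i$ has drift

$$
b_i=qp'(x_i)-\tau(x_i)+2p(x_i)\Big(g_I(x_i)+\sum_{j\ne i}\frac q{x_i-x_j}\Big),
$$

and $\langle x_i,x_j\rangle=\delta_{ij}\,2\theta p(x_i)/q$.

For $n\ge1$ put $t_n=S^J_{y^n}-S^I_{y^n}$, where $J$ is a large interval. The $t_n$ are Laurent coefficients of $g_I$ at infinity, and together with $k$ they determine $g_I$. They are linearly equivalent to the number $\kappa-q\sum x_i$ together with the moments of $\mu|_{\mathbb R\setminus I}$. By (14),

$$
\langle x_i,t_n\rangle=0.
$$

Consider test functions $f=\phi(x_1,\dots,x_k)\,\psi(t_1,\dots,t_n)$ on $\mathcal U$, extended by zero. We require that:

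- $\phi$ is smooth, with compact support in the open simplex;
- $\psi$ is smooth, with compact support;
- on the support of $\psi$, the quantity $|\kappa|+\mu(\mathbb R)$ is bounded, and the remaining particles stay at a distance from $I$ that is bounded below.

Moments determine the weak topology on measures with bounded support, and the mass of a particle near $I$ is bounded below. So every point of $\mathcal U$ lies in the interior of the support of such a function.

The support of $f$ is closed in $\mathcal F$ and contained in $\mathcal U$. The drift $Af$ and the bracket of $f$ are bounded. Since trajectories are continuous, the local statements of Section 4.3 patch together along successive exit times. Thus $f(F_t)-\int_0^tAf(F_s)\,ds$ is a martingale.

Let $h$ be a second test function. Write $f_t=f(F_t)$ and $h_t=h(F_t)$. For the stationary process, reversibility gives

$$
\mathbb E\,(f_t-f_0)(h_t-h_0)=-2\,\mathbb E\,f_0(h_t-h_0).
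$$

Dividing by $t$ and letting $t\to0$, we get

$$
\int\langle f,h\rangle\,d\mathbb M=-2\int f\,Ah\;d\mathbb M.
$$

If the support of $\psi$ is small enough, we may choose $h$ equal to $x_i$ near the support of $f$. We obtain

$$
\int_{\mathcal U}\psi\Big(\frac\theta q\,p(x_i)\,\partial_i\phi+b_i\,\phi\Big)d\mathbb M=0.
$$

Here $\psi$ may be multiplied by any bounded smooth function of finitely many $t_n$, and countably many cutoffs $\psi$ suffice to cover $\mathcal U$. Consequently, for almost every $g_I$, the conditional law $\varrho$ of $(x_1,\dots,x_k)$ satisfies

$$
\partial_i\Big(\frac\theta q\,p(x_i)\,\varrho\Big)=b_i\,\varrho,\qquad i=1,\dots,k,
$$

in the sense of distributions on the open simplex.

The density $\varrho_0$ given in statement 3 solves the same system, because

$$
\partial_i\log\varrho_0=\frac{q\,b_i}{\theta\,p(x_i)}-\frac{p'(x_i)}{p(x_i)}.
$$

The distribution $\varrho/\varrho_0$ therefore has zero gradient on a connected open set, and so is constant. Coinciding particles have probability zero by statement 2. This proves statement 3 for the intervals under consideration.

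In particular, no fixed point of $\mathbb R\setminus\{0,1\}$ carries a particle with positive probability. The initial assumption on the endpoints thus holds for every $I$, and Theorem 1.3 is proved. ∎

## Appendix. Proof of Proposition 2.1

We use the familiar device of commuting the Pieri operator with the Laplace–Beltrami operator. Write $\partial_i=\partial/\partial u_i$, and put

$$
\mathcal H_0=\mathcal H-\theta(N-1)\sum_iD_i=\sum_iD_i^2+2\theta\sum_{i<j}X_{ij},\qquad X_{ij}=\frac{u_iu_j}{u_i-u_j}(\partial_i-\partial_j).
$$

The eigenvalue of $\mathcal H_0$ on $\Phi_\lambda$ is $\sum\lambda_i(\lambda_i-2\theta(i-1))$. It increases by $2c_i+1$ when $\lambda$ is replaced by $\lambda+e_i$.

Set $R_0=\sum u_i$ and $R_{k+1}=\frac12([\mathcal H_0,R_k]-R_k)$. By (J3),

$$
R_k\Phi_\lambda=\sum_ic_i^k\,V_i^+(\lambda)\,\Phi_{\lambda+e_i}.
$$

Since $X_{ij}$ annihilates $\sum u_l$, we have $R_1=\sum u_iD_i$. The vector field $u_i^2\partial_i+u_j^2\partial_j$ annihilates $1/u_j-1/u_i$, whence

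$$
[X_{ij},\,u_i^2\partial_i+u_j^2\partial_j]=\frac{2u_iu_j}{u_i-u_j}(D_i-D_j).
$$

Also $[D_i^2,u_iD_i]=u_i(2D_i+1)D_i$. Therefore

$$
R_2=\sum_iu_iD_i^2+2\theta\sum_{i<j}\frac{u_iu_j}{u_i-u_j}(D_i-D_j).
$$

Split $\mathcal D_N$ into its homogeneous parts of degrees $1$, $-1$ and $0$.

- The part of degree $1$ is $R_2-(z+z')R_1+zz'R_0$. It produces the upward rates in (5).
- The part of degree $-1$ is obtained from $R_2-(w+w')R_1+ww'R_0$ by inverting all variables. Under this inversion $c_i$ becomes $-c^*_{N+1-i}$, so this part produces the downward rates.
- The part of degree $0$ is $-2\mathcal H+(z+z'-w-w')\sum D_i-N(zz'+ww')$. It acts diagonally on the $\Phi_\lambda$.

Finally, $\mathcal D_N\Phi_\lambda$ vanishes at $(1,\dots,1)$, where every $\Phi_\nu$ equals $1$. The diagonal coefficient is thus minus the sum of the rates, as required. ∎
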